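\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qtn}[thm]{Question}
\newtheorem*{cvn}{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathcal C}
\newcommand{\tb}{\mathbf t}
\newcommand{\nb}{\mathbf n}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Immersions of spheres into spheres]{On spaces of immersions of spheres
into spheres\\ with constrained curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58D10, 53C42. Secondary: 57R42, 58E05.}
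\keywords{h-principle; immersions; geodesic curvature; principal curvatures;
Morse theory; equivariant cohomology}

\begin{abstract}
Let $J\subset(0,\pi)$ be an open interval of length $L<\pi$. We determine the
homotopy type of the space of closed curves on $\Ss^2$ whose geodesic
curvature lies in $\cot J$. It is the product of $\SO_3$ with a space obtained
from two copies of $\Omega\Ss^3$ by wedging on one sphere of dimension
$2\lceil mL/(\pi-L)\rceil-2$ for each $m\ge1$. This was previously known only
for $L=\pi/2$. Different values of $L$ give different homotopy types.

We also show that, in every dimension, immersions $\Ss^n\to\Ss^{n+1}$ with
principal curvatures in $\cot J$ fail to satisfy the h-principle, however
close $L$ is to $\pi$.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\begin{cvn}
In this paper $n\ge1$, $J\subset(0,\pi)$ is an open interval of length
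$L<\pi$, and $I=\cot J$. Every open interval $I\neq\R$ arises in this way.
Spaces of immersions carry the $C^\infty$-topology.
\end{cvn}

\subsection*{Motivation}
Let $\F$ be the space of immersions $\Ss^n\to\Ss^{n+1}$, and let $\F(I)$ be
the subspace of those whose principal curvatures lie in $I$. There are two
extreme possibilities for such a space. It may be \emph{rigid}, that is,
weakly equivalent to its subspace of parametrized round spheres. Or it may
satisfy the \emph{h-principle}, meaning that its inclusion into the space of
all immersions is a weak equivalence.

For $n\ge2$ and a simply-connected ambient space form of curvature
$-\kappa^2$, P.~Z\"uhlke \cite{Z1} proved rigidity when $I$ overlaps or is
disjoint from $[-\kappa,\kappa]$. He conjectured the h-principle when $I$
contains $[-\kappa,\kappa]$ in its interior; in euclidean space this is seen
by scaling. For the ambient space $\Ss^{n+1}$ he proved rigidity when $n\ge2$
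and $L<\pi/2$ \cite{Z2}, and asked in \cite{Z1} for the homotopy type when
$L>\pi/2$.

For $n=1$ the problem is much older. By a theorem of S.~Smale \cite{Smale},
$\F$ has the homotopy type of $\SO_3\times(\Omega\Ss^3\sqcup\Omega\Ss^3)$.
J.~Little \cite{Little} showed in 1970 that the closed curves of positive
geodesic curvature form three components, not two. Their homotopy type was
found by N.~Saldanha \cite{Saldanha}; this is the case $L=\pi/2$. For general
$L$, Saldanha and Z\"uhlke \cite{SZ} proved that there are
$\lfloor\pi/L\rfloor+1$ components, and that all but two are equivalent to
$\SO_3$. The remaining two have been expected to involve wedges of
$\Omega\Ss^3$ with spheres (see \cite{SZ,Zhou}). To our knowledge their
homotopy type was not known for any $L\ne\pi/2$.

\subsection*{Summary of results}
Our main theorem solves the problem for $n=1$. For $m\ge1$ set
\begin{equation}\label{E:dm}
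  d_m=2\Big\lceil\frac{mL}{\pi-L}\Big\rceil-2 .
\end{equation}
A wedge summand $\Ss^0$ contributes an isolated point.

\begin{thm}\label{T:curves}
The space of closed immersed curves on $\Ss^2$ with geodesic curvature in $I$
is homotopy equivalent to
\[
  \SO_3\times\Big[\big(\Omega\Ss^3\vee\Ss^{d_1}\vee\Ss^{d_3}\vee\Ss^{d_5}
  \vee\cdots\big)\sqcup\big(\Omega\Ss^3\vee\Ss^{d_2}\vee\Ss^{d_4}\vee
  \Ss^{d_6}\vee\cdots\big)\Big].
\]
\end{thm}

For $L=\pi/2$ we get $d_m=2m-2$, which is Saldanha's theorem for closed
curves. Counting the $m$ with $d_m=0$ gives the number of components found in
\cite{SZ}. Neither result is used in the proof. For a new example, take
$I=(-\sqrt3,\sqrt3)$, so that $L=2\pi/3$; the dimensions are then
$2,6,10,14,\dots$.

By Theorem \ref{T:curves}, the sum of the rational Betti numbers of $\F(I)$ in
degrees at most $d$ is asymptotic to $d(\pi+L)/L$. This has the following
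consequence.

\begin{crl}
For $n=1$, the spaces $\F(\cot J)$ and $\F(\cot J')$ are homotopy equivalent
if and only if $J$ and $J'$ have the same length.
\end{crl}

The idea of the proof is to construct a functional $A=\int\psi(k)\,ds$ of the
curvature $k$ which is adapted to $I$. Along every nonconstant solution of its
Euler--Lagrange equation, the curvature oscillates with the same period, and
during one period the curve turns about a fixed axis by the same angle
$2(\pi-L)$. If $L/\pi$ is irrational, no such solution closes up. The only
critical points of $A$ are then the great circles, and the one traversed $m$
times has exactly $d_m$ ascending directions. Curves on which $A$ is large are
long, and long curves are flexible; they account for $\Omega\Ss^3$.

In higher dimensions we do not determine the homotopy type. We prove that the
second of the two extreme possibilities never occurs.

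\begin{thm}\label{T:hyper}
For every $n\ge1$ and every open interval $I\neq\R$, the inclusion
$\F(I)\hookrightarrow\F$ fails to induce an isomorphism on homology with
$\Z/2$ coefficients. In particular, it is not a weak homotopy equivalence.
\end{thm}

Since $\F$ is the increasing union of the open sets $\F((-c,c))$, it follows
that these spaces never stabilize. For each $c$ there is $c'>c$ such that
$\F((-c,c))\hookrightarrow\F((-c',c'))$ is not a weak equivalence.

\subsection*{Related results and problems}
C.~Zhou \cite{Zhou} constructed exotic homotopy and cohomology classes in
spaces of spherical arcs with bounded curvature and certain prescribed end
frames. The analogous spaces on flat surfaces are described in \cite{SZflat}.
M.~Gromov \cite{Gromov} poses the general problem of finding the homotopy
types of spaces of immersions with bounded normal curvature.

Several of our tools are borrowed. The reduction to a symmetric interval by
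parallel translation is from \cite{SZ,Z2}. That loops make a curve flexible is
a theme of \cite{Little,Saldanha,SZ}, and in \cite{Saldanha} the extra spheres
are also dual to contractible submanifolds of finite codimension. The use of
an irrational rotation to suppress closed orbits is modelled on A.~Katok's
Finsler spheres \cite{Katok}. The proof of Proposition \ref{P:critical} begins
with a special case of Pontryagin's maximum principle, and the flow in
\S\ref{S:morse} is a continuous version of the Frank--Wolfe method \cite{FW}.

\begin{qtn}
For $n\ge2$, is $\F(I)$ still rigid when $L$ is slightly larger than $\pi/2$?
\end{qtn}

\begin{qtn}
What is the analogue of Theorem \ref{T:curves} for arcs with arbitrary
prescribed end frames?
\end{qtn}

\subsection*{Outline of the sections}
Section \ref{S:basic} fixes notation and describes curves by their length and
curvature. The functional is defined in \S\ref{S:functional}, where its
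critical points are found. In \S\ref{S:morse} we show that each of them
contributes one cell. Long curves are treated in \S\ref{S:long}, which ends
with the proof of Theorem \ref{T:curves}. Theorem \ref{T:hyper} is proved in
\S\ref{S:hyper}, independently of \S\S\ref{S:functional}--\ref{S:long}.

\section{Basic terminology}\label{S:basic}

We regard $\Ss^n$ as the equator $x_{n+2}=0$ of $\Ss^{n+1}\subset\R^{n+2}$,
with inclusion $\iota$.

\begin{dfn}
Let $f\in\F$ and $x\in\Ss^n$. Consider the linear map of $\R^{n+2}$ which
sends $x$ to $f(x)$, agrees with $df_x$ on $T_x\Ss^n$, and sends $e_{n+2}$ to
a unit normal $\nu_f(x)$. We choose the normal that makes its determinant
positive. The orthogonal factor in its polar decomposition is denoted by
$\Phi_f(x)\in\SO_{n+2}$. The principal curvatures of $f$ are the eigenvalues
of $-df^{-1}\circ d\nu_f$. We write $\F_*$ and $\F_*(I)$ for the subspaces
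defined by $\Phi_f(e_1)=1$.
\end{dfn}

The action of $\SO_{n+2}$ by post-composition gives
$\F\cong\SO_{n+2}\times\F_*$ and $\F(I)\cong\SO_{n+2}\times\F_*(I)$. By the
Smale--Hirsch theorem \cite{Hirsch}, $f\mapsto\Phi_f$ is a weak equivalence
from $\F_*$ to the space of continuous based maps
$(\Ss^n,e_1)\to(\SO_{n+2},1)$. Set
\[
  p=\frac{\pi}{\pi-L}>1,\qquad R=\frac{\pi}{2p},\qquad c=\cot R .
\]
Then $d_m$ is twice the number of integers $j$ with $m<j<pm$.

\begin{lem}\label{L:parallel}
There is a homeomorphism $\F(I)\to\F((-c,c))$ which is homotopic, as a map
into $\F$, to the inclusion.
\end{lem}
\begin{proof}
Let $f_r=\cos r\,f+\sin r\,\nu_f$. On a principal direction of curvature
$\cot\rho$, with $\rho\in J$, we have
$df_r=\frac{\sin(\rho-r)}{\sin\rho}\,df$. Thus, as long as
$J-r\subset(0,\pi)$, the map $f_r$ is an immersion with normal
$\cos r\,\nu_f-\sin r\,f$ and principal curvatures $\cot(\rho-r)$. Moreover
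$f=(f_r)_{-r}$. Let $r$ move from $0$ to the value for which $J-r=(R,\pi-R)$.
\end{proof}

From now on $I=(-c,c)$. Until the end of \S\ref{S:long} we take $n=1$.

\begin{dfn}
A \emph{control} is a pair $\omega=(s,\kappa)$ with $s>0$ and
$\kappa\in L^\infty[0,1]$. It determines a curve $\gamma=\gamma_\omega$ of
length $s$ and curvature $k=\kappa/s$ through
\begin{equation}\label{E:frenet}
  \gamma'=s\tb,\qquad \tb'=-s\gamma+\kappa\nb,\qquad \nb'=-\kappa\tb,\qquad
  (\gamma,\tb,\nb)(0)=(e_1,e_2,e_3).
\end{equation}
Lift the path $(\gamma,\tb,\nb)$ in $\SO_3$ to a path in the group $\Ss^3$
starting at $1$, and let $E(\omega)\in\Ss^3$ be its endpoint. The control is
\emph{closed} if $E(\omega)=\pm1$.
\end{dfn}

We write $\omega*\omega'$ for the concatenation of two controls,
reparametrized with constant speed. Then
$E(\omega*\omega')=E(\omega)E(\omega')$. The control $\sigma_m=(2\pi m,0)$
describes a great circle traversed $m$ times, and $E(\sigma_m)=(-1)^m$.

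The frame has angular velocity $s\nb+\kappa\gamma$. Identifying tangent
vectors of $\Ss^3$ with angular velocities, we get by variation of constants
\begin{equation}\label{E:dE}
  dE_\omega(\dot s,\dot\kappa)=\int_0^1(\dot s\,\nb+\dot\kappa\,\gamma)\,dt
  \in\R^3 .
\end{equation}
On bounded sets of controls we also use the weak-$*$ topology, which is
metrizable; we call it \emph{weak}. By the Arzel\`a--Ascoli theorem, weak
convergence of controls implies uniform convergence of the frames. Hence $E$
and the kernel of $dE$ in \eqref{E:dE}, namely the pair $(\nb,\gamma)$, are
weakly continuous. We give $\Ss^3$ a bi-invariant distance $d$.

\begin{lem}\label{L:correct}
For every control $\omega$, $dE_\omega$ maps $\R\times C^\infty(\R/\Z)$ onto
$\R^3$. Given a weakly compact set $\mathcal K$ of controls and $\delta>0$,
there are $\epsilon>0$, a finite-dimensional subspace
$V\subset\R\times C^\infty(\R/\Z)$, and a continuous map $v(\omega,g)\in V$,
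defined for $\omega\in\mathcal K$ and $d(g,E(\omega))\le\epsilon$, such that
\[
  E\big(\omega+v(\omega,g)\big)=g,\qquad \|v(\omega,g)\|_\infty\le\delta,
  \qquad v\big(\omega,E(\omega)\big)=0 .
\]
\end{lem}
\begin{proof}
Suppose that $\lambda\in\R^3$ is orthogonal to the image. Then
$\gen{\lambda,\gamma}\equiv0$, so $\gen{\lambda,\tb}\equiv0$ and
$\gen{\lambda,\nb}$ is the constant $\pm|\lambda|$. Its integral vanishes, so
$\lambda=0$.

By compactness, a single finite-dimensional $V$ is mapped onto $\R^3$ for all
$\omega\in\mathcal K$. Apply the inverse function theorem to
$v\mapsto E(\omega+v)$ on the orthogonal complement of $\ker dE_\omega$ in
$V$. This map and its derivative are continuous in $(\omega,v)$, so the
estimates are uniform and the inverse is continuous.
\end{proof}

\begin{dfn}
Let $\C$ be the open convex cone $\{|\kappa|<cs\}$ in the Banach space
$\R\times C^0(\R/\Z)$. Set $\X^\pm=\C\cap E^{-1}(\pm1)$; these are Banach
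manifolds by Lemma \ref{L:correct}. A \emph{family} is a collection of
controls $\omega_z$, continuous in $\R\times L^1$ with respect to a parameter
$z$ in a compact space, such that $|\kappa_z|\le c's_z$ for a fixed $c'<c$.
\end{dfn}

Families are preserved by cutting and concatenation. The next lemma allows us
to use them in place of continuous maps into $\X^\pm$.

\begin{lem}\label{L:smooth}
Let $(\omega_z)$ be a family with $E(\omega_z)=q=\pm1$. It extends to a family
$(\omega_{z,\eta})$, $0\le\eta\le\eta_0$, with $\omega_{z,0}=\omega_z$ and
$E(\omega_{z,\eta})=q$, which for $\eta>0$ is continuous in
$\R\times C^\infty(\R/\Z)$. Over a compact set of parameters on which
$\omega_z$ is continuous in $\R\times C^r(\R/\Z)$, $r\in\{0,\infty\}$, the
extension is continuous in that space up to $\eta=0$.

In particular, $\F_*(I)$ is weakly equivalent to $\X^+\sqcup\X^-$.
\end{lem}
\begin{proof}
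Convolve $\kappa_z$, as a periodic function, with a nonnegative mollifier of
width $\eta$. This preserves the bound $|\kappa_z|\le c's_z$. For small $\eta$
the endpoint is near $q$, and Lemma \ref{L:correct}, with $\delta$ small,
restores it. For the last assertion, constant-speed reparametrization
deformation retracts $\F_*(I)$ onto the space of smooth elements of
$\X^+\sqcup\X^-$. Apply the first assertion to families over discs.
\end{proof}

\section{A functional whose critical points are great circles}
\label{S:functional}

Let $u(\theta)=(\cos\theta,\sin\theta)$. For $|\theta|\le R$ define
\[
  w(\theta)=\cos(p\theta)\,u(\theta)-p\sin(p\theta)\,u'(\theta),
  \qquad\text{so that}\quad w'(\theta)=(1-p^2)\cos(p\theta)\,u'(\theta).
\]
The first coordinate of $w$ is positive, $w(0)=(1,0)$, and
$w(\pm R)=p(\sin R,\mp\cos R)$. Also $\det(w,w')=(1-p^2)\cos^2(p\theta)$ is
negative for $|\theta|<R$. Hence the rays through $w(\theta)$ sweep out the
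sector $\Sigma=\{(s,\kappa)\in\R^2:|\kappa|\le cs\}$ exactly once. Define a
continuous function $\ell=\ell_p$ on $\Sigma$ by
\[
  \ell\big(t\,w(\theta)\big)=t\qquad(t\ge0),
\]
and write $\ell(s,\kappa)=s\,\psi(\kappa/s)$.

\begin{lem}\label{L:ell}
\begin{enumerate}
\item[(a)] In the interior of $\Sigma$, $\ell$ is smooth, with gradient
$u(\theta)/\cos(p\theta)$ at $t\,w(\theta)$.
\item[(b)] On $(-c,c)$ we have $\psi''<0$, and $\psi'$ maps this interval onto
$\R$. Moreover $\psi(0)=1$, $\psi'(0)=0$ and $\psi''(0)=-1/(p^2-1)$. In
particular $\ell$ is concave, and $0<\psi(c)\le\psi\le1$.
\item[(c)] If $1<p'<p$, the sector of $p'$ is contained in $\Sigma$, and
$\ell_{p'}\le\ell_p$ on it. As $p'\to p$, $\ell_{p'}\to\ell_p$ locally
uniformly in the interior of $\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) holds because $\gen{u,w}=\cos(p\theta)$ and $\gen{u,w'}=0$.

The slope $k(\theta)$ of $w(\theta)$ has negative derivative, equal to $1-p^2$
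at $\theta=0$. By (a), $\psi'(k(\theta))=\sin\theta/\cos(p\theta)$. This
function of $\theta$ has positive derivative, equal to $1$ at $0$, and tends
to $\pm\infty$ as $\theta\to\pm R$. This proves (b).

A concave homogeneous function is the infimum of its tangent linear functions.
Therefore
\[
  \ell_p=\inf_{|\theta|<\pi/(2p)}\frac{\gen{u(\theta),\,\cdot\,}}
  {\cos(p\theta)} .
\]
Decreasing $p$ enlarges both the range of $\theta$ and the denominators. This
gives the inequality in (c). The convergence is clear from the definition.
\end{proof}

\begin{dfn}
For a control with $|\kappa|\le cs$, let
\[
  A(\omega)=\int_0^1\ell(s,\kappa(t))\,dt .
\]
We say that $\omega'\in\C$ \emph{improves} $\omega$ if
$dE_\omega(\omega'-\omega)=0$ and $A(\omega')>A(\omega)$.
\end{dfn}

The functional $A$ is the integral of $\psi(k)$ with respect to arc length. It
is additive under concatenation, and
\begin{equation}\label{E:compare}
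  \psi(c)\,s\le A(\omega)\le s,\qquad A(\sigma_m)=2\pi m .
\end{equation}
It is smooth on $\C$. Being concave and continuous in $\R\times L^1$, it is
weakly upper semicontinuous.

\begin{prp}\label{P:critical}
Suppose that $p$ is irrational. Let $\omega$ be a closed control with
$|\kappa|\le cs$. If $\omega$ cannot be improved, then $\omega=\sigma_m$ for
some $m\ge1$.
\end{prp}
\begin{proof}
The convex set
\[
  \big\{\big(dE_\omega(\omega'-\omega),\,x\big):\ \omega'\in\C,\
  x<A(\omega')-A(\omega)\big\}\subset\R^3\times\R
\]
does not contain $0$. Hence there is a nonzero pair $(\lambda,\lambda_0)$,
with $\lambda_0\ge0$, such that
\[
  \lambda_0\big(A(\omega')-A(\omega)\big)\le
  \gen{\lambda,dE_\omega(\omega'-\omega)}\qquad(\omega'\in\C).
\]
By density, this holds for all controls $\omega'$ with $|\kappa'|\le cs'$.
Taking $\omega'=2\omega$ shows that $\lambda\neq0$, so we may assume that
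$|\lambda|=1$. Put $a=\gen{\lambda,\nb}$, $b=\gen{\lambda,\gamma}$ and
$h=\gen{\lambda,\tb}$. These are Lipschitz functions of period $1$, and
\begin{equation}\label{E:abh}
  a^2+b^2+h^2=1,\qquad a'=-\kappa h,\qquad b'=sh,\qquad h'=\kappa a-sb .
\end{equation}

By \eqref{E:dE}, $\omega$ minimizes
$\int_0^1\big(as'+b\kappa'-\lambda_0\ell(s',\kappa')\big)\,dt$. Varying
$\kappa'$ shows that, for almost every $t$, the curvature $k(t)$ attains the
minimum
\[
  M(t)=\min_{|x|\le c}\big(a(t)+b(t)x-\lambda_0\psi(x)\big).
\]
Scaling $\omega$ shows that $\int_0^1M=0$. The function $M$ is Lipschitz. For
almost every $t_0$, the nonnegative function
$a+b\,k(t_0)-\lambda_0\psi(k(t_0))-M$ vanishes at $t_0$ and is differentiable
there. Therefore $M'=a'+kb'=0$ almost everywhere, and $M\equiv0$.

We shall measure longitudes about the axis $\lambda$. The longitude of a
moving unit vector $v\ne\pm\lambda$ has derivative
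$\gen{\lambda,v\times v'}/(1-\gen{\lambda,v}^2)$.

\smallskip
\emph{Case 1: $\lambda_0=0$.} Here $a=c|b|$, and $k=-c\operatorname{sign}b$
wherever $b\neq0$. At a zero of $b$ we have $h=\pm1$, so the zeros are simple.
There is at least one zero, for otherwise $h'=-s(1+c^2)b$ would have constant
sign. Thus $\gamma$ consists of $j\ge1$ arcs of circles of radius $R$. Each
arc meets the great circle $\lambda^\perp$ only at its endpoints, and does so
orthogonally; hence it is a semicircle.

The longitude of $\gamma$ has derivative $sa/(1-b^2)\ge0$, so it advances by
$2R=\pi/p$ along each arc. As $\gamma$ is closed, $j\pi/p\in2\pi\Z$. This is
impossible.

\smallskip
\emph{Case 2: $\lambda_0>0$.} By Lemma \ref{L:ell}\,(b), the minimum is
attained only at an interior point, which depends smoothly on $b$. Since
$M=0$, the vector $(a,b)$ is $\lambda_0$ times the gradient of $\ell$ at
$(s,\kappa)$. Reparametrize the curve so that $\ell(s,\kappa)\equiv1$. The
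speed $s$ is then variable, but \eqref{E:frenet} and \eqref{E:abh} keep their
form. By Lemma \ref{L:ell}\,(a),
\[
  (s,\kappa)=w(\theta),\qquad (a,b)=r\,u(\theta),\qquad
  r\cos(p\theta)=\lambda_0
\]
for some functions $r>0$ and $\theta\in(-R,R)$. Equations \eqref{E:abh} become
\[
  r'=ph\sin(p\theta),\qquad r\theta'=h\cos(p\theta),\qquad
  h'=-pr\sin(p\theta).
\]
Setting $\xi=r\sin(p\theta)$, we obtain
\[
  \xi'=ph,\qquad h'=-p\xi,\qquad \xi^2+h^2=1-\lambda_0^2 .
\]

If $\lambda_0=1$, then $\theta\equiv0$, so $\kappa\equiv0$ and $\gamma$ is a
great circle. Suppose that $\lambda_0<1$. Then $(\xi,h)$ has least period
$2\pi/p$, and the closed curve consists of an integer number $j\ge1$ of
periods. Since $\tb\times\tb'=s\nb+\kappa\gamma$, the longitude of $\tb$ has
derivative
\[
  \frac{as+b\kappa}{r^2}=\frac{\lambda_0}{\lambda_0^2+\xi^2}.
\]
Over one period it therefore advances by
\[
  \frac1p\int_0^{2\pi}\frac{\lambda_0\,dx}
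  {\lambda_0^2+(1-\lambda_0^2)\sin^2x}=\frac{2\pi}{p}.
\]
Hence $2\pi j/p\in2\pi\Z$, which is again impossible.
\end{proof}

\section{Crossing a critical level}\label{S:morse}

For each integer $m\ge-1$ let
\[
  \X_m=\{\omega\in\C:\ E(\omega)=(-1)^m,\ A(\omega)>2\pi m\}.
\]
Thus $\X_{-1}=\X^-$, $\X_0=\X^+$ and $\X_m\subset\X_{m-2}$. The aim of this
section is the following result, in which $p$ is arbitrary.

\begin{prp}\label{P:cell}
For each $m\ge1$ there is a disc $D\subset\X_{m-2}$ of dimension $d_m$, with
$\partial D\subset\X_m$, such that the natural map
$\X_m\cup_{\partial D}D\to\X_{m-2}$ from the adjunction space is a weak
equivalence.
\end{prp}

Fix $q=\pm1$, the corresponding manifold $\X=\X^\pm$, and a large number $S$.
Let $\mathcal B$ be the set of controls with $E(\omega)=q$, $|\kappa|\le cs$
and $s\le S$. For these, $\int_0^1\tb=0$ and $|\tb'|\le s\sqrt{1+c^2}$, so $s$
is bounded away from $0$. Hence $\mathcal B$ is weakly compact.

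\begin{lem}\label{L:target}
Suppose that $p$ is irrational. Every $\omega_0\in\mathcal B$ has a weak
neighborhood $\mathcal U$ in $\mathcal B$ and a map $N$, from $\mathcal U$
into a compact subset of $\C$, with the following properties.
\begin{enumerate}
\item[(a)] $N$ is smooth on $\mathcal U\cap\X\cap\{s<S\}$, and $N(\omega)$
improves $\omega$ whenever $\omega\in\mathcal U$ is not a great circle.
\item[(b)] If $\omega_0=\sigma_m$ and $2\pi m<S$, then $\sigma_m$ is a
hyperbolic zero of the vector field $\omega\mapsto N(\omega)-\omega$ on $\X$.
Its unstable space has dimension $d_m$, and consists of the vectors $(0,v)$
with $v$ a linear combination of $\cos(2\pi jt)$ and $\sin(2\pi jt)$,
$m<j<pm$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $\omega_0$ is not a great circle. By Proposition
\ref{P:critical} it is improved by some $\omega'\in\C$. Choose a
three-dimensional space $V$ of smooth periodic variations on which
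$dE_{\omega_0}$ is invertible, and set
\[
  N(\omega)=\omega'-(dE_\omega|_V)^{-1}dE_\omega(\omega'-\omega).
\]
This is weakly continuous, and $N(\omega_0)=\omega'$. By upper semicontinuity
of $A$, $N(\omega)$ improves $\omega$ for all $\omega$ weakly near $\omega_0$.

Now let $\omega_0=\sigma_m$, whose normal is $\nb\equiv e_3$. For $\omega$
weakly near $\sigma_m$, we look for $N(\omega)$ of the form $(y,yk_\lambda)$,
where $y>0$, $\lambda\in\R^3$ and
\[
  k_\lambda(t)=(\psi')^{-1}\big(\gen{\lambda,\gamma_\omega(t)}\big).
\]
We determine $(y,\lambda)$ by the four equations
\begin{equation}\label{E:implicit}
  \int_0^1\big(\psi(k_\lambda)-k_\lambda\psi'(k_\lambda)\big)\,dt
  =\int_0^1\gen{\lambda,\nb_\omega}\,dt,\qquad
  dE_\omega\big((y,yk_\lambda)-\omega\big)=0 .
\end{equation}
For $\omega=\sigma_m$ they are solved by $(y,\lambda)=(2\pi m,e_3)$. Their
linearization in $(y,\lambda)$ at this point is
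\[
  \gen{\dot\lambda,e_3}=0,\qquad
  \dot y\,e_3+\frac{2\pi m}{\psi''(0)}\int_0^1\gen{\dot\lambda,\gamma}\,
  \gamma\,dt=0 ,
\]
which has only the zero solution. The equations and their derivatives in
$(y,\lambda)$ are weakly continuous in $\omega$, and they are smooth for
$\omega\in\C$. So the implicit function theorem defines $N$ on a weak
neighborhood of $\sigma_m$, with $N(\sigma_m)=\sigma_m$. The functions
$k_\lambda$ are periodic, uniformly Lipschitz and uniformly small. Hence the
values of $N$ lie in a compact subset of $\C$.

The definition of $k_\lambda$ and the first equation in \eqref{E:implicit} say
that $dA_{N(\omega)}=\gen{\lambda,dE_\omega(\cdot)}$. By concavity,
$N(\omega)$ therefore maximizes $A$ among all $\omega'\in\C$ with
$dE_\omega(\omega'-\omega)=0$. Proposition \ref{P:critical} now gives (a).

It remains to prove (b). By \eqref{E:dE}, the tangent space $T$ of $\X$ at
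$\sigma_m$ consists of the vectors $(0,v)$ with $v$ orthogonal to
$\cos(2\pi mt)$ and $\sin(2\pi mt)$. Since $N(\omega)-\omega$ is a tangent
vector field vanishing at $\sigma_m$, $dN$ maps $T$ to itself. Let
$x=2\pi mt$ be arc length, and let $\dot\gamma$ be the variation of the curve
in the direction $(0,v)\in T$. The periodic function
$z=\gen{e_3,\dot\gamma}$ satisfies $(\partial_x^2+1)z=v/(2\pi m)$. The
corresponding variation of $k_\lambda$ is
\[
  \frac{z+\gen{\dot\lambda,\gamma}}{\psi''(0)},
\]
and $\gen{\dot\lambda,\gamma}$ is annihilated by $\partial_x^2+1$. Therefore
\[
  dN=-(p^2-1)\,(\partial_x^2+1)^{-1}\qquad\text{on }T.
\]
This operator is compact. Its eigenvalue on the Fourier modes of order
$j\ge0$, $j\neq m$, is
\[
  \frac{p^2-1}{(j/m)^2-1}.
\]
This number is never $1$, and it exceeds $1$ exactly when $m<j<pm$.
\end{proof}

We use the local stable manifold theorem in the following form
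\cite[\S1]{AM}. Let a smooth vector field on a Banach manifold have a
hyperbolic zero. In a suitable chart let $U_r=B^s_r\times B^u_r$ be the
product of the open $r$-balls in the stable and unstable spaces. For small
$r_0$, the set $W_{\rm loc}$ of points whose forward orbit stays in $U_{r_0}$
is a forward invariant submanifold tangent to the stable space, and its points
converge to the zero. For each $r\le r_0$, $W_{\rm loc}\cap U_r$ is forward
invariant and is the graph of a map $B_r^s\to B_r^u$. Reversing time gives the
local unstable manifold.

\begin{proof}[Proof of Proposition \ref{P:cell}]
Suppose first that $p$ is irrational. Take $q=(-1)^m$ and
$S>(2\pi m+2)/\psi(c)$.

\smallskip
\emph{Step 1: The flow.} Cover $\mathcal B$ by finitely many neighborhoods as
in Lemma \ref{L:target}, with maps $N_i$. We may arrange that each great
circle lies in the closure of its own neighborhood only. The weak topology of
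$\mathcal B$ is generated by $s$ and the Fourier coefficients of $\kappa$.
Hence there is a subordinate partition of unity $(\rho_i)$ made of smooth
functions of finitely many of these. Let $N=\sum\rho_iN_i$. Its values lie in
a compact convex set $\mathcal K\subset\C$.

Choose a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,2\pi m+1]$
and to $0$ on $[2\pi m+2,\infty)$. By \eqref{E:compare}, the equation
\[
  \dot\omega=\chi(A(\omega))\,\big(N(\omega)-\omega\big)
\]
defines a smooth vector field on $\X$. The forward orbit of $\omega$ stays in
the convex hull of $\{\omega\}\cup\mathcal K$, which is a compact subset of
$\C$. It is therefore defined for all positive time and precompact. By
concavity,
\[
  dA_\omega\big(N(\omega)-\omega\big)\ge A(N(\omega))-A(\omega)>0
\]
unless $\omega$ is a great circle.

Let $Y=\X_{m-2}$. An orbit in $Y$ which never enters $\X_m$ can only
accumulate at great circles of level in $(2\pi(m-2),2\pi m]$. So it converges
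to $\sigma_m$. Let $W$ be the set of initial points of such orbits; it is
closed in $Y$.

We use the following observation twice. If an open subset $Y'$ of a forward
invariant set $Y''$ is itself forward invariant, and every orbit in $Y''$
enters $Y'$, then $Y'\hookrightarrow Y''$ is a weak equivalence. Indeed, the
flow carries each compact subset of $Y''$ into $Y'$. In particular,
$\X_m\hookrightarrow Y\setminus W$ is a weak equivalence.

\smallskip
\emph{Step 2: $W$ coincides with $W_{\rm loc}$ near $\sigma_m$.} Otherwise
there are $\omega_i\in W\setminus W_{\rm loc}$ converging to $\sigma_m$. Their
orbits lie in the closed convex hull of
$\{\omega_i\}_i\cup\{\sigma_m\}\cup\mathcal K$, which is compact. The points
where they first leave $U_{r_0}$ thus accumulate at some $\omega^*\in W$
different from $\sigma_m$. At these exit points, $A$ lies between
$A(\omega_i)$ and $2\pi m$, so $A(\omega^*)=2\pi m$. Then the orbit of
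$\omega^*$ enters $\X_m$ immediately, which is a contradiction.

\smallskip
\emph{Step 3: The cell.} Let $U=U_r\subset Y$ be so small that
$W\cap U=W_{\rm loc}\cap U$. The open set $(Y\setminus W)\cup U$ is forward
invariant and every orbit in $Y$ enters it. So its inclusion into $Y$ is a
weak equivalence.

Let $D$ be any embedded $C^1$ disc in $\X$ which is centered at $\sigma_m$,
is tangent there to the unstable space, and satisfies
$D\setminus\{\sigma_m\}\subset\X_m$. A small disc in the local unstable
manifold is an example. Shrinking $D$ concentrically changes the map
$(D,\partial D)\to(Y,\X_m)$ only by a homotopy, so we may assume that
$D\subset U$ is very small. Since $D$ is transverse to the graph
$W\cap U$, the inclusion $\partial D\to U\setminus W$ is a homotopy
equivalence. Hence all three vertical arrows in
\[
\begin{array}{ccccc}
  \X_m&\longleftarrow&\partial D&\longrightarrow&D\\
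  \downarrow&&\downarrow&&\downarrow\\
  Y\setminus W&\longleftarrow&U\setminus W&\longrightarrow&U
\end{array}
\]
are weak equivalences. The homotopy pushout of the top row is
$\X_m\cup_{\partial D}D$, and that of the bottom row is
$(Y\setminus W)\cup U$. This proves the proposition for irrational $p$, and
for every disc $D$ as above.

\smallskip
\emph{Step 4: Rational $p$.} Write $\X_j(p')$ for the space defined with $p'$
in place of $p$. By Lemma \ref{L:ell}\,(c), the $\X_j(p')$ with $p'<p$ are
open subsets of $\X_j$ which increase with $p'$ and exhaust it.

Choose an irrational $p_0<p$ such that $[p_0m,pm)$ contains no integer. The
unstable space in Lemma \ref{L:target}\,(b) is the same for all irrational
$p'\in[p_0,p)$, and has dimension $d_m$. A disc $D$ as in Step 3 for $p_0$ is
therefore such a disc for all these $p'$. The maps
$\X_m(p')\cup_{\partial D}D\to\X_{m-2}(p')$ are weak equivalences, and hence
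so is their increasing union.
\end{proof}

\section{Long curves}\label{S:long}

A long curve can follow a large motion of its final frame, because each unit
of its length can absorb a small part of that motion.

\begin{lem}\label{L:absorb}
For every $c'<c$ there is $\epsilon>0$ with the following property. Let
$K\ge1$ be an integer, and let $(\omega_z)$ be a family with
$|\kappa_z|\le c's_z$ and $s_z\ge K$. Let $g_{z,\tau}\in\Ss^3$ be continuous
in $z$ and $\tau\in[0,1]$, with $g_{z,0}=E(\omega_z)$ and
\[
  d(g_{z,\tau},g_{z,\tau'})\le\epsilon\qquad\text{whenever }
  |\tau-\tau'|\le1/K .
\]
Then there is a family $(\omega_{z,\tau})$, of lengths at least $s_z/2$, with
$\omega_{z,0}=\omega_z$ and $E(\omega_{z,\tau})=g_{z,\tau}$. If $g_{z,\tau}$
is independent of $\tau$ for some $z$, then so is $\omega_{z,\tau}$.
\end{lem}
\begin{proof}
Apply Lemma \ref{L:correct} to the set of controls with $s=1$ and
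$|\kappa|\le c'$. Take $\delta$ so small that the corrected controls have
length at least $1/2$ and curvature at most $(c+c')/2$ in absolute value. This
determines $\epsilon$.

We omit $z$ from the notation. Cut $\omega$ into $K$ arcs of length $1$,
followed by a remainder. Let $h_1,\dots,h_K\in\Ss^3$ be the values of $E$ on
these arcs. Put
\[
  b_i=h_1\cdots h_{i-1},\qquad
  a_i=g_{\tau(K-i+1)/K}\;g_{\tau(K-i)/K}^{-1}\qquad(1\le i\le K),
\]
with $b_1=1$. The element $h_i'=b_i^{-1}a_ib_ih_i$ is within $\epsilon$ of
$h_i$. Correct the $i$-th arc so that its endpoint becomes $h_i'$, and
concatenate the corrected arcs with the remainder. Since
$h_1'\cdots h_K'=a_1\cdots a_K\,h_1\cdots h_K$ and
$a_1\cdots a_K=g_\tau g_0^{-1}$, the new endpoint is $g_\tau$.
\end{proof}

Sending a control to its lifted frame maps $\X_m$ to the space of paths in
$\Ss^3$ from $1$ to $q=(-1)^m$. We identify this space with $\Omega\Ss^3$,
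which is simply-connected, and call the map $\Gamma$.

Suppose that $F\colon\Ss^j\to\X_m$ is extended to a family $\bar F$ of
controls over the disc $D^{j+1}$. This is always possible, since $\C$ is
convex. Under the isomorphism $\pi_j(\Omega\Ss^3)\cong\pi_{j+1}(\Ss^3,q)$, the
class of $\Gamma\circ F$ corresponds to that of $E\circ\bar F$.

\begin{prp}\label{P:long}
Let $m\ge-1$. The map $\Gamma\colon\X_m\to\Omega\Ss^3$ is surjective on all
homotopy groups. If $j<d_{m+2}$, then every map $F\colon\Ss^j\to\X_m$ for
which $\Gamma\circ F$ is null-homotopic is itself null-homotopic.
\end{prp}
\begin{proof}
By Lemma \ref{L:smooth} and the continuity of $A$ in $\R\times L^1$, it
suffices to construct all spheres and homotopies as families on which $E=q$
and $A>2\pi m$. By \eqref{E:compare}, the last condition holds for all
sufficiently long controls.

Let $h\colon(D^{j+1},\partial D^{j+1})\to(\Ss^3,q)$ be given, and fix
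$z_0\in\partial D^{j+1}$. Apply Lemma \ref{L:absorb} to
$g_{z,\tau}=h((1-\tau)z_0+\tau z)$ and the constant family $\sigma_{m'}$,
where $m'\equiv m\pmod2$ is large. The family $\omega_{z,1}$ has endpoint
$h(z)$, and its restriction to the boundary represents the class of $h$. This
proves surjectivity.

Now let $F$ be as in the statement, with an extension $\bar F$ into $\C$. Then
$E\circ\bar F$ is homotopic to the constant $q$, relative to the boundary. For
a large even integer $i$, apply Lemma \ref{L:absorb} to this homotopy and to
the family $\sigma_i*\bar F$, which has the same endpoints as $\bar F$. We
obtain a disc of long controls with endpoint $q$ whose boundary is
$\sigma_i*F$. So $\sigma_i*F$ is null-homotopic in $\X_m$. Fix such an $i$. It
remains to show that $F\simeq\sigma_i*F$ in $\X_m$.

Choose $p'<p$ so close to $p$ that $F$ maps into $\X_m(p')$ and $d_{m+2}$ has
the same value for $p'$ as for $p$. Let $c'<c$ be the curvature bound
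corresponding to $p'$. The numbers $d_{m+2},d_{m+4},\dots$ associated with
$p'$ all exceed $j$. By Proposition \ref{P:cell} for $p'$, $F$ is therefore
homotopic in $\X_m$ to maps $F'$ whose values have curvature bounded by $c'$
and are as long as we wish.

For $\tau\in[0,1]$ let $\beta_\tau=(2\pi i\tau,0)$ be the initial arc of
$\sigma_i$, understood to be empty when $\tau=0$. The loop
$\tau\mapsto E(\beta_\tau)^{-1}q$ is based at $q$. Since $\Ss^3$ is
simply-connected, there is a homotopy $g_{u,\tau}$ of loops based at $q$, from
the constant loop at $u=0$ to this loop at $u=1$. It does not depend on $F'$,
and neither does the number $\epsilon$ of Lemma \ref{L:absorb} for $c'$.

Take $F'$ long enough for that lemma to apply, with parameter
$(z,u)\in\Ss^j\times[0,1]$. We get controls $\omega_{z,u,\tau}$ with endpoint
$g_{u,\tau}$, equal to $F'(z)$ when $u=0$ or $\tau=0$. Let
$F''(z)=\omega_{z,1,1}$. Then
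\[
  u\mapsto\omega_{z,u,1}\qquad\text{and}\qquad
  \tau\mapsto\beta_\tau*\omega_{z,1,\tau}
\]
are homotopies through long controls with endpoint $q$. The first goes from
$F'$ to $F''$, and the second from $F'$ to $\sigma_i*F''$. Concatenation with
$\sigma_i$ preserves the conditions $E=q$ and $A>2\pi m$. Therefore
\[
  F\simeq F'\simeq\sigma_i*F''\simeq\sigma_i*F'\simeq\sigma_i*F .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:curves}]
The sequence $d_m$ is nondecreasing, even, and tends to infinity. By
Proposition \ref{P:long}, $\Gamma\colon\X_m\to\Omega\Ss^3$ is bijective on
$\pi_j$ for $j<d_{m+2}$. In particular, $\X_m$ is simply-connected when
$d_{m+2}>0$.

Consider the cell $D$ of Proposition \ref{P:cell}. If $d_m=0$, it is an
isolated point. If $d_m>0$, its attaching map becomes null-homotopic in
$\Omega\Ss^3$, because $\Gamma$ extends over $D$. Since $d_m-1<d_{m+2}$, the
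attaching map is null-homotopic in $\X_m$. In both cases there is a map
$\Ss^{d_m}\to\X_{m-2}$ which, together with the inclusion of $\X_m$, gives a
weak equivalence
\begin{equation}\label{E:wedge}
  \X_m\vee\Ss^{d_m}\to\X_{m-2}.
\end{equation}

Fix a parity of $m$, and let $\X$ be the corresponding space $\X^\pm$. Let $Z$
be a CW approximation of the homotopy limit of the tower
$\cdots\subset\X_{m+2}\subset\X_m\subset\cdots\subset\X$. In each degree the
homotopy groups of the tower are eventually constant. Hence
$Z\to\Omega\Ss^3$ is a weak equivalence, and the connectivity of $Z\to\X_M$
tends to infinity with $M$. Consider the map
\[
  Z\vee\bigvee_m\Ss^{d_m}\to\X ,
\]
where $m\ge1$ has the given parity. Its restriction to the subwedge with
$m\le M$ factors, up to homotopy, through
$\X_M\vee\bigvee_{m\le M}\Ss^{d_m}$. The latter is weakly equivalent to $\X$
by \eqref{E:wedge}. Letting $M\to\infty$, we conclude that the map is a weak
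equivalence.

By Lemmas \ref{L:parallel} and \ref{L:smooth}, $\F(I)$ is weakly equivalent to
$\SO_3\times(\X^-\sqcup\X^+)$. Being open in a metrizable Fr\'echet manifold,
$\F(I)$ has the homotopy type of a CW complex \cite{Palais}. So the weak
equivalence is a homotopy equivalence.
\end{proof}

\section{Hypersurfaces of $\Ss^{n+1}$}\label{S:hyper}

Let $n\ge1$ be arbitrary, and recall that $I=(-c,c)$. The proof of Theorem
\ref{T:hyper} rests on a difference between genuine and formal immersions. A
curvature bound makes the equator an isolated fixed point of a group of
reflections. Among formal immersions, it is indistinguishable, in any given
range of degrees, from fixed points which wrap a great circle many times
around itself.

Let $G\cong(\Z/2)^n$ be the group of diagonal matrices with entries $\pm1$
which fix $e_1$ and $e_2$. Its fixed set in $\Ss^{n+1}$ is the great circle
$\Ss^1$ through $e_1$ and $e_2$. It acts on $\F_*$ by $g\cdot f=gfg^{-1}$.
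This changes principal curvatures at most by a sign, so it preserves
$\F_*(I)$.

Let $\mathcal M$ be the topological group of based maps
$(\Ss^n,e_1)\to(\SO_{n+2},1)$. The group $G$ acts on it by the automorphisms
$(g\cdot y)(x)=g\,y(g^{-1}x)\,g^{-1}$. There are equivariant maps
\[
  \F_*(I)\xrightarrow{\ \Phi\ }\mathcal M
  \xrightarrow{\ \rho\ }\Omega\Ss^{n+1},\qquad
  \rho(y)(x)=y(x)x\quad(x\in\Ss^1).
\]
They satisfy $\rho(\Phi_f)=f|_{\Ss^1}$ and $\Phi_\iota=1$. Let
$\gamma_m\in\Omega\Ss^{n+1}$ be the circle $\Ss^1$ traversed $m$ times.

We write $H_G^*$ for Borel equivariant cohomology with $\Z/2$ coefficients. A
class $\alpha$ restricts at a fixed point $x$ to an element $\alpha|_x$ of
$H^*(BG)=(\Z/2)[w_1,\dots,w_n]$. This ring is an integral domain. A
representation of $G$ without trivial summands has nonzero Euler class, since
that class is a product of nonzero linear forms.

\begin{lem}\label{L:thom}
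There are invariant subsets $\mathcal Z\subset\mathcal G$ of $\F_*(I)$, with
$\mathcal Z$ closed and $\mathcal G$ open, and an integer $d\ge1$, such that:
\begin{enumerate}
\item[(a)] some class $\tau\in H^d_G(\F_*(I))$ vanishes on the complement of
$\mathcal Z$ and has $\tau|_\iota\ne0$;
\item[(b)] the restriction of $\rho\circ\Phi$ to $\mathcal G$ is equivariantly
homotopic to the constant map $\gamma_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal G$ consist of those $f\in\F_*(I)$ which are diffeomorphisms onto
a graph
\[
  \big\{\cos u(x)\,x+\sin u(x)\,e_{n+2}:\ x\in\Ss^n\big\},\qquad
  \|u\|_{C^1}<1 .
\]
This set is open and invariant. The bound on the principal curvatures bounds
$\|u\|_{C^2}$ uniformly on $\mathcal G$.

Let $\mathcal H$ be the sum of the spaces of spherical harmonics of degree at
most $k$. Let $P(f)\in\mathcal H$ be the $L^2$-projection of $u$, and put
$\mathcal Z=P^{-1}(0)$. If $k$ is large, then $\|u\|_{C^1}\le1/2$ on
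$\mathcal Z$. Otherwise the Arzel\`a--Ascoli theorem would produce a nonzero
function orthogonal to all spherical harmonics. Fix such a $k$. An immersion
which is a limit of elements of $\mathcal Z$ then projects to $\Ss^n$ by a
local diffeomorphism of degree $\pm1$, so it is again a graph. Thus
$\mathcal Z$ is closed in $\F_*(I)$.

The map $P$ is equivariant for the natural linear action of $G$ on
$\mathcal H$, in which the reflection in the equator acts by $-1$. Let
$d=\dim\mathcal H$. The Thom class of $\mathcal H$ pulls back under $P$ to
\[
  H^d_G(\mathcal G,\mathcal G\setminus\mathcal Z)\cong
  H^d_G\big(\F_*(I),\F_*(I)\setminus\mathcal Z\big).
\]
Let $\tau$ be its image in $H^d_G(\F_*(I))$. Then $\tau|_\iota$ is the Euler
class of $\mathcal H$, which is nonzero. This proves (a).

For (b), first shrink $u$ to $0$. This deforms $f\in\mathcal G$ to a
diffeomorphism $g$ of $\Ss^n$ which fixes $e_1$ and has symmetric positive
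definite derivative there. In stereographic coordinates with origin $e_1$, the
maps $x\mapsto g(tx)/t$ converge to $dg_0$ as $t\to0$. The convergence is
uniform on $\Ss^n$, and locally uniform in $g$. Finally, join $dg_0$ linearly
to the identity. All three steps fix $e_1$ and commute with $G$. Restricting
them to $\Ss^1$ gives the required homotopy.
\end{proof}

\begin{lem}\label{L:alpha}
For every $m>1$ there is $\alpha\in H_G^*(\Omega\Ss^{n+1})$ with
$\alpha|_{\gamma_1}=0$ and $\alpha|_{\gamma_m}\neq0$.
\end{lem}
\begin{proof}
This is the perfection argument of Atiyah and Bott \cite{AB}. Append a short
positively oriented arc of $\Ss^1$ to each loop. This is an equivariant
equivalence between $\Omega\Ss^{n+1}$ and the space of paths from $e_1$ to a
nearby point of $\Ss^1$. On the latter, the energy is an invariant Morse
function \cite{Milnor}. Its critical points are geodesics running along
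$\Ss^1$, so they are fixed by $G$. Their negative spaces are sums of copies of
the representation spanned by $e_3,\dots,e_{n+2}$, and so have nonzero Euler
classes.

Let $\Lambda^-\subset\Lambda^+$ be sublevel sets just below and just above a
critical point. The group $H_G^*(\Lambda^+,\Lambda^-)$ is a free
$H^*(BG)$-module on a Thom class, which restricts to the Euler class at the
critical point. So it injects into $H_G^*(\Lambda^+)$, and
$H_G^*(\Lambda^+)\to H_G^*(\Lambda^-)$ is onto. Consequently each Thom class
extends to the whole path space. The extension is nonzero at its own critical
point and zero at all lower ones. Take for $\alpha$ the class of the geodesic
which extends $\gamma_m$.
\end{proof}

Let $R_x$ denote reflection in the hyperplane $x^\perp$, and define
$y\in\mathcal M$ by $y(x)=R_xR_{e_1}$. This element is fixed by $G$. If
$x\in\Ss^1$ has angle $\theta$, then $y(x)$ rotates $\Ss^1$ by $2\theta$.
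Hence its pointwise powers satisfy $\rho(y^K)=\gamma_{2K+1}$.

\begin{lem}\label{L:power}
Let $d\ge1$ and $K=|G|^d$. Then $\tau|_{y^K}=\tau|_1$ for every
$\tau\in H^d_G(\mathcal M)$.
\end{lem}
\begin{proof}
Let $EG$ be a contractible free $G$-CW complex. We claim that, for each
$j\ge0$, the constant map $EG\to\mathcal M$ with value $y^{|G|^j}$ is
equivariantly homotopic to a map equal to $1$ on the $j$-skeleton.

The formula for $y(x)$ makes sense for all $x\in\Ss^{n+1}$, so $y$ lies in the
identity component of $\mathcal M$. This is the case $j=0$. Suppose that an
equivariant map equals $1$ on the $(j-1)$-skeleton. The obstruction to making
it equal to $1$ on the $j$-skeleton lies in $H^j(G;\pi_j\mathcal M)$. It is
additive under pointwise multiplication, and this group is annihilated by
$|G|$. So the obstruction vanishes for the $|G|$-th power of the map, which
proves the claim by induction.

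Take $j=d$. The classes $\tau|_{y^K}$ and $\tau|_1$ then agree on the
$d$-skeleton of $BG$, and hence are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hyper}]
By Lemma \ref{L:parallel} we may take $I=(-c,c)$. Suppose that
$\F(I)\hookrightarrow\F$ induces an isomorphism on homology with $\Z/2$
coefficients. By the K\"unneth formula and the Smale--Hirsch theorem, so does
$\Phi\colon\F_*(I)\to\mathcal M$. The spectral sequence of the Borel
construction then shows that
\[
  \Phi^*\colon H_G^*(\mathcal M)\to H_G^*(\F_*(I))
\]
is an isomorphism.

Let $\tau$ and $d$ be as in Lemma \ref{L:thom}, and write
$\tau=\Phi^*\bar\tau$. Let $K=|G|^d$, and let $\alpha$ be given by Lemma
\ref{L:alpha} for $m=2K+1$. The class $\Phi^*\rho^*\alpha$ vanishes on
$\mathcal G$, by Lemma \ref{L:thom}\,(b). The class $\tau$ vanishes on the
complement of $\mathcal Z$. These two open sets cover $\F_*(I)$, so the
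product of the two classes is zero. Therefore $\bar\tau\cdot\rho^*\alpha=0$.
Restricting to the fixed point $y^K$ and using Lemma \ref{L:power}, we obtain
\[
  0=\bar\tau|_{y^K}\cdot\alpha|_{\gamma_{2K+1}}
   =\tau|_\iota\cdot\alpha|_{\gamma_{2K+1}} .
\]
Both factors are nonzero elements of the integral domain $H^*(BG)$. This
contradiction proves the theorem.
\end{proof}

\end{document}
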